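\documentclass[reqno,12pt]{amsart}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\bB}{{\mathbb{B}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\sC}{{\mathcal{C}}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\ip}[2]{\langle #1 , #2 \rangle}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Rigidity for arbitrarily small H\"older exponents]
{Rigidity of proper holomorphic maps for arbitrarily small H\"older exponents}
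\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in high dimension any positive amount of H\"older regularity
makes a proper holomorphic map of balls rigid.  For every $\alpha>0$ and all
large $n$, a proper map $\bB^n\to\bB^N$ that is $C^\alpha$ near one boundary
point is rational if $N\le n^{1+\alpha/26}$, and linear if $N\le 2n-2$.
Continuity alone is known not to suffice.  We also prove that, for large $n$
and $N\le 2n-2$, a $C^\alpha$ proper map between arbitrary smoothly bounded
strictly pseudoconvex domains is an asymptotically isometric immersion near
the boundary, and is H\"older continuous with every exponent below $1/2$.
The proofs follow an invariant of the map, its defect in the Schwarz lemma,
towards the boundary by means of a comparison inequality for Gaussian
vectors.
\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

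Let $\bB^n\subset\C^n$ be the unit ball and let $2\le n\le N$.
A holomorphic map
\begin{equation}
F\colon\bB^n\to\bB^N
\end{equation}
is \emph{proper} if $\norm{F(z)}\to1$ as $\norm z\to1$.  Maps $F$ and $G$ are
\emph{spherically equivalent} if $F\circ\tau=\chi\circ G$ for automorphisms
$\tau$ and $\chi$ of the two balls, and we call $F$ \emph{linear} if it is
spherically equivalent to $z\mapsto(z,0)$.

The classification of proper maps up to this equivalence has an algebraic
part and an analytic part.  The algebraic part concerns rational maps.
These have computable invariants, such as the degree and the generic initial
ideals of Grundmeier and Lebl~\cite{GL}, and in low codimension there are
complete lists.  The analytic part is to decide which maps belong to the
algebraic theory: how much boundary regularity forces a proper map to be
rational, or linear?

When $N=n$ no regularity is needed, by Alexander's
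theorem~\cite{Alexander}.  In positive codimension the subject starts with
Webster~\cite{Webster}, who proved that $C^3$ proper maps
$\bB^n\to\bB^{n+1}$, $n\ge3$, are linear.  Faran~\cite{Faran} proved
linearity for $N\le 2n-2$ when the map is holomorphic past the boundary, and
Huang~\cite{Huang99} lowered the hypothesis to $C^2$.
Forstneri\v{c}~\cite{Forstneric89} proved that $C^{N-n+1}$ maps are rational,
and Huang, Ji, and Xu~\cite{HJX05} showed that $C^3$ is enough when
$N\le n(n+1)/2$.  In the H\"older range, Huang, Park, Skenderi, Srimurthy,
Wen, and Zimmer~\cite{HPSSWZ} recently proved linearity for exponents
$\alpha>1/2$, assuming that the map has a Zariski dense group of symmetries.

Some regularity is necessary.  L\o w~\cite{Low} and
Forstneri\v{c}~\cite{Forstneric86} constructed nonrational proper maps that
are continuous on the closed ball, and Dor~\cite{Dor} did so with $N=n+1$
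for every $n\ge2$.  See Stens\o nes~\cite{Stensones} for constructions of
proper maps with H\"older boundary values.

In this article we show that, as the dimension grows, the H\"older exponent
needed for rigidity tends to zero.  No symmetry is assumed.  The first main
result is the following.

\begin{thm}\label{thm:holder}
For every $\alpha\in(0,1]$ there is an $n_0(\alpha)$ with the following
property.  Suppose $n\ge n_0(\alpha)$, and $F\colon\bB^n\to\bB^N$ is a proper
holomorphic map that is H\"older continuous with exponent $\alpha$ up to the
boundary near some point of the sphere.
\begin{enumerate}[(i)]
\item If $N\le n^{1+\alpha/26}$, then $F$ is rational.
\item If $N\le 2n-2$, then $F$ is linear.
\end{enumerate}
\end{thm}

By Dor's examples, H\"older continuity cannot be replaced by continuity in
either part.  In the range (i), every theorem on rational proper maps becomes
a theorem on $C^\alpha$ maps.  This applies to the classifications of
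Huang--Ji~\cite{HJ01} and Huang--Ji--Xu~\cite{HJX06}, and to the invariance
of the generic initial ideal in~\cite{GL}.

Theorem~\ref{thm:holder} follows from a quantitative statement, in which
neither properness nor continuity up to the boundary is assumed.

\begin{thm}\label{thm:growth}
There is an absolute constant $c>0$ with the following property.  Let
$0<\alpha\le1$ and
\begin{equation}\label{eq:range}
2\le n\le N\le \frac{c\,n^{1+\alpha/25}}{\log n}.
\end{equation}
Suppose $F\colon\bB^n\to\bB^N$ is holomorphic and
$1-\norm{F(z)}\le C(1-\norm z)^\alpha$ for some $C$ and all $z\in\bB^n$ near
some point of the sphere.  Then $F$ is a rational proper map.
\end{thm}

In particular, for large $n$ the exponent $\alpha=26\log\log n/\log n$
already gives linearity when $N\le 2n-2$.

The phenomenon is not special to balls.  Let $\Omega$ be a bounded strictly
pseudoconvex domain with $C^\infty$ boundary.  Write $\Omega=\{\varrho>0\}$,
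where $-\varrho$ is a smooth defining function that is strictly
plurisubharmonic near $\overline\Omega$.  We give $\Omega$ the K\"ahler
metric $\abs{v}_\Omega^2=\partial_v\bar\partial_v(-\log\varrho)$.  The
second main result is a regularity theorem.

\begin{thm}\label{thm:domains}
For every $\alpha\in(0,1]$ there is an $n_1(\alpha)$ with the following
property.  Let $n_1(\alpha)\le n\le N\le 2n-2$, and let $\Omega\subset\C^n$
and $\Omega'\subset\C^N$ be bounded strictly pseudoconvex domains with
$C^\infty$ boundaries.  Suppose $F\colon\Omega\to\Omega'$ is a proper
holomorphic map of class $C^\alpha(\overline\Omega)$.  Then
\begin{equation}
\frac{\abs{dF_a v}_{\Omega'}}{\abs{v}_\Omega}\to1
\qquad\text{as $a\to\partial\Omega$, uniformly in $v\ne0$.}
\end{equation}
In particular $F$ is an immersion near the boundary.  Moreover,
$F\in C^{\alpha'}(\overline\Omega)$ for every $\alpha'<1/2$.
\end{thm}

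These results concern large dimensions only.  The thresholds $n_0$ and $n_1$
that the proof gives are very large, and we do not claim that the constant
$25$ is optimal.

The idea of the proof is as follows.  A holomorphic map of balls does not
increase the hyperbolic metric, and we call the loss its defect.  If the
defect is degenerate everywhere, then the map is linear fractional on many
lines, and so it is rational.  Otherwise we show that the defect propagates.
From a point where it has many positive eigenvalues we can move $n^{1/25}$
times closer to the sphere, while the product of one of these eigenvalues
with $1-\norm F^2$ drops by at most a factor of order $(N/n)\log n$.  Iterating contradicts H\"older continuity.  To find the next
point we use the second derivatives of $F$ to couple two Gaussian vectors.
Coupling them cannot decrease the mean square of any holomorphic polynomial.
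It increases the mean square of $F$ by a definite amount, because $F$ has few
components.

Linearity along affine subspaces, and its use in proving rationality, go back
to Huang's work on geometric rank~\cite{Huang03} and to~\cite{HJX05}, where
$C^3$ boundary regularity is assumed.  Our Gaussian inequality is a relative
of Bombieri's inequality~\cite{BBEM} and of the complex Gaussian product
inequality of Arias-de-Reyna~\cite{Arias}.  The passage to general domains
uses Pinchuk's scaling method~\cite{Pinchuk}.

In section~\ref{section:defect} we define the defect and treat the degenerate
case.  Section~\ref{section:gauss} contains the Gaussian lemmas, and
section~\ref{section:prop} the propagation estimate.  We prove
Theorems~\ref{thm:holder} and~\ref{thm:growth} in
section~\ref{section:balls}, and Theorem~\ref{thm:domains} in
section~\ref{section:domains}.

\section{The defect of a holomorphic map}\label{section:defect}

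In every dimension write $\rho(z)=1-\norm z^2$.  The hyperbolic metric of the
ball is
\begin{equation}\label{eq:metric}
\abs v_z^2=\partial_v\bar\partial_v(-\log\rho)(z)
=\frac{\norm v^2}{\rho(z)}+\frac{\abs{\ip vz}^2}{\rho(z)^2}.
\end{equation}
Automorphisms are linear fractional and preserve this metric.  Let
$\varphi_a$ be the standard involution exchanging $0$ and $a$.  Then
(see~\cite[\S2.2]{Rudin})
\begin{equation}\label{eq:aut}
\rho\bigl(\varphi_a(z)\bigr)=\frac{\rho(a)\rho(z)}{\abs{1-\ip za}^2},
\qquad\text{and}\qquad
\varphi_a(z)=a-\sqrt{\rho(a)}\,z\quad\text{if $\ip za=0$.}
\end{equation}

\begin{defn}
The \emph{defect} of a holomorphic map $F\colon\bB^n\to\bB^N$ at $z$ is the
Hermitian form $v\mapsto\abs v_z^2-\abs{dF_zv}_{F(z)}^2$.  We denote its
eigenvalues with respect to $\abs\cdot_z^2$ by
\begin{equation}
1\ge\lambda_1^F(z)\ge\cdots\ge\lambda_n^F(z)\ge0 .
\end{equation}
\end{defn}

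The last inequality is the Schwarz lemma.  The eigenvalues are invariants of
spherical equivalence: $\lambda_i^{\chi\circ F\circ\tau}=\lambda_i^F\circ\tau$.

\begin{example}
A linear map has zero defect.  The Whitney map
$(z_1,\ldots,z_{n-1},z_nz_1,\ldots,z_n^2)$ has eigenvalues $1,0,\ldots,0$ at
the origin.  For $z\mapsto z\otimes z$, whose image spans a space of
dimension $n(n+1)/2$, all eigenvalues at the origin equal $1$.
\end{example}

Suppose $G\colon\bB^n\to\bB^N$ is holomorphic and $G(0)=0$.  Let
$G=\sum_{k\ge1}G_k$ be its homogeneous expansion.  The defect at $0$ is given
by the matrix $D=I-G_1^*G_1$.

\begin{lemma}\label{lemma:coeff}
For every unit vector $z\in\C^n$,
\begin{equation}
\sum_{k\ge2}\norm{G_k(z)}^2\le\ip{Dz}z,
\qquad\text{and}\qquad
\abs{\ip{G_k(z)}{G_1(z)}}\le2\ip{Dz}z\quad\text{for $k\ge2$.}
\end{equation}
\end{lemma}

\begin{proof}
Parseval's identity for $t\mapsto G(tz)$ gives
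$\sum_{k\ge1}\norm{G_k(z)}^2\le1$, which is the first inequality.  As
$\norm{G(tz)}\le\abs t$, the function $1-\ip{G(tz)}{G_1(z)}/t$ has nonnegative
real part on the unit disc.  Its value at $0$ is $\ip{Dz}z$, so the second
inequality is Carath\'eodory's coefficient bound.
\end{proof}

We use two published rigidity theorems.  Let $2\le n\le N$ and let
$F\colon\bB^n\to\bB^N$ be holomorphic.
\begin{enumerate}[(A)]
\item Suppose $F$ extends holomorphically across a point $p$ of the sphere and
takes the sphere near $p$ into the sphere.  Then $F$ is a rational proper map
without poles on the closed ball
(Forstneri\v{c}~\cite[Theorem~1.4]{Forstneric89},
Cima--Suffridge~\cite{CS}).
\item If $F$ is proper, $F$ is holomorphic near the closed ball, and
$N\le2n-2$, then $F$ is linear (Faran~\cite{Faran}).
\end{enumerate}

\begin{lemma}\label{lemma:rational}
Let $2\le n\le N$ and let $F\colon\bB^n\to\bB^N$ be holomorphic.  If
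$\lambda_n^F$ vanishes on a nonempty open set, then $F$ is a rational proper
map without poles on the closed ball.
\end{lemma}

\begin{proof}
The product of the eigenvalues is real-analytic, so $\lambda_n^F\equiv0$.
Given $a\in\bB^n$, take $v\ne0$ in the kernel of the defect at $a$.  By
Lemma~\ref{lemma:coeff}, the map $\varphi_{F(a)}\circ F\circ\varphi_a$ is a
linear isometry on the corresponding line through $0$.  Hence, for some
$b\in\C$,
\begin{equation}\label{eq:line}
(1-bt)\bigl(F(a+tv)-F(a)\bigr)=t\,dF_av
\qquad\text{whenever $a+tv\in\bB^n$.}
\end{equation}
Furthermore, $\norm F\to1$ at the boundary of the disc
$\Delta_a=(a+\C v)\cap\bB^n$.

Let $F_k(a,v)$ be the coefficient of $t^k$ in $F(a+tv)$.  Equation
\eqref{eq:line} says that $F_{k+1}(a,v)=bF_k(a,v)$ for all $k\ge1$.  For each
$i$, the solutions $(a,v,b)$ with $v_i=1$ thus form a complex analytic set,
which is a countable union of complex manifolds.  Together these manifolds
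project onto $\bB^n$.  By Sard's theorem one of the projections is a
submersion somewhere.  So \eqref{eq:line} has a holomorphic family of
solutions $v(a)\ne0$, $b(a)$, for $a$ near some $a_0$.

The $t$ with $\norm{a_0+tv(a_0)}=1$ form a circle.  Choose $t_0$ on it with
$b(a_0)t_0\ne1$ and $\det(I+t_0\,dv_{a_0})\ne0$; only finitely many points are
excluded.  Then $a\mapsto a+t_0v(a)$ is a biholomorphism from a neighborhood
of $a_0$ to a neighborhood of the boundary point $p=a_0+t_0v(a_0)$.  Equation
\eqref{eq:line} with $t=t_0$ extends $F$ holomorphically across $p$.

Finally, each $\Delta_a$ has a boundary point within distance
$\sqrt{\rho(a)}$ of $a$.  Therefore the extension has norm $1$ on a dense
subset of the sphere near $p$, and so everywhere on the sphere near $p$.
Now apply (A).
\end{proof}

\section{A Gaussian comparison}\label{section:gauss}

Let $V=\C^q$ and $W=\C^m$, where $q\le m$, have orthonormal bases $(e_i)$ and
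$(f_\nu)$.  Let $B\colon V\times W\to\C^N$ be a nonzero bilinear map.  Write
$B(x)\colon W\to\C^N$ for the linear map $B(x,\cdot)$, and put
\begin{equation}
h=\frac1{qm}\sum_{i,\nu}\norm{B(e_i,f_\nu)}^2 .
\end{equation}
Let $X,X'\in V$ and $\xi\in\C^N$ be random vectors whose coordinates are
independent, rotation invariant complex Gaussians, with
$\E\abs{X_i}^2=\E\abs{X'_i}^2=1/q$ and $\E\abs{\xi_i}^2=1$.  Define
\begin{equation}
Y=(mh)^{-1/2}B(X)^*\xi\in W .
\end{equation}
Since $\E\tr B(X)B(X)^*=mh$, we have $\E\norm Y^2=1$.  The pairs $(X,Y)$ and
$(X',Y)$ have the same marginals, but only the first is coupled.

We recall two standard facts; see~\cite[Chapters 3 and 5]{Janson}.  First, for
multi-indices $\mu,\mu'$ there is a Wick polynomial $H_{\mu\mu'}(X)$, equal to
$X^\mu\bar X^{\mu'}$ plus terms of lower degree, and orthogonal to all
polynomials of lower degree.  These polynomials are mutually orthogonal, and
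$\E\abs{H_{\mu\mu'}}^2=\mu!\,\mu'!\,q^{-\abs\mu-\abs{\mu'}}$.  Second, a
polynomial $\eta$ of degree at most $4$ in Gaussian variables satisfies the
hypercontractive inequality
\begin{equation}\label{eq:hyper}
\norm\eta_{L^s}\le s^2\norm\eta_{L^2}\qquad(s\ge2).
\end{equation}

\begin{lemma}\label{lemma:wick}
Let $\Phi\colon V\times W\to\C^N\times\C^{N'}$ be a holomorphic polynomial
map.  Suppose the part of bidegree $(1,1)$ of its first $N$ components is
$\sigma B$, where $\sigma>0$.  Then
\begin{equation}
\E\norm{\Phi(X,Y)}^2\ge\E\norm{\Phi(X',Y)}^2+\frac mN\,\sigma^2h .
\end{equation}
\end{lemma}

\begin{proof}
Write $\Phi=\sum\Phi_{kl}$, with $\Phi_{kl}$ of degree $k$ in $x$ and degree
$l$ in $y$.  The laws of $(X,Y)$ and $(X',Y)$ are both invariant under
$(x,y)\mapsto(e^{i\theta}x,e^{i\theta'}y)$.  For the first pair, replace $X$
by $e^{i\theta}X$ and $\xi$ by $e^{i(\theta+\theta')}\xi$.  So the $\Phi_{kl}$
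are orthogonal for both laws, and we may treat them one at a time.  The
constant term contributes equally to both sides.

Fix $\xi$ and $(k,l)\ne(0,0)$.  As $Y$ is linear in $\bar X$, there are
vectors $c_{\mu\mu'}$ with
\begin{equation}
\Phi_{kl}(x,Y)=\sum_{\abs\mu=k,\ \abs{\mu'}=l}c_{\mu\mu'}\,x^\mu\bar X^{\mu'} .
\end{equation}
Let $\E_\xi$ denote expectation with $\xi$ fixed.  By independence,
\begin{equation}
\E_\xi\norm{\Phi_{kl}(X',Y)}^2
=\sum\norm{c_{\mu\mu'}}^2\mu!\,\mu'!\,q^{-k-l}
=\E_\xi\Bigl\lVert\sum c_{\mu\mu'}H_{\mu\mu'}(X)\Bigr\rVert^2 .
\end{equation}
On the other hand, $\Phi_{kl}(X,Y)=\sum c_{\mu\mu'}H_{\mu\mu'}(X)+R(X)$, where
$R$ has lower degree and the same mean as $\Phi_{kl}(X,Y)$.  The two summands
are orthogonal, and hence
\begin{equation}
\E_\xi\norm{\Phi_{kl}(X,Y)}^2\ge
\E_\xi\norm{\Phi_{kl}(X',Y)}^2+\norm{\E_\xi\Phi_{kl}(X,Y)}^2 .
\end{equation}
We discard the last term unless $(k,l)=(1,1)$.  The first $N$ components of
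$\E_\xi\Phi_{11}(X,Y)$ are $\sigma(mh)^{-1/2}\Gamma\xi$, where
$\Gamma=\E\,B(X)B(X)^*$ is a Hermitian $N\times N$ matrix of trace $mh$.  The
lemma follows, since
$\E\norm{\Gamma\xi}^2=\tr\Gamma^2\ge(mh)^2/N$.
\end{proof}

Next we check that both laws are concentrated near a sphere.

\begin{lemma}\label{lemma:conc}
Suppose $\norm{B(x,y)}^2\le M\norm x^2\norm y^2$.  Let $z_0\in V\oplus W$ with
$\norm{z_0}\le1$, and let $0<\sigma\le1$.  Let $Z$ be either
$z_0+\sqrt\sigma(X+Y)$ or $z_0+\sqrt\sigma(X'+Y)$, and put
$\eta=\norm Z^2-\norm{z_0}^2-2\sigma$.  Then $\E\eta=0$ and
$\E\eta^2\le CM/(qh)$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
The two cases are identical.  In the first, since $V\perp W$,
\begin{equation}
\eta=2\sqrt\sigma\Re\ip{X+Y}{z_0}+\sigma(\norm X^2-1)+\sigma(\norm Y^2-1).
\end{equation}
Each term has mean zero.  We have $h\le M$, while $\E\abs{\ip X{z_0}}^2$ and
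the variance of $\norm X^2$ are at most $1/q$.  If $y_0$ is the $W$ component
of $z_0$, then
\begin{equation}
\E\abs{\ip Y{z_0}}^2=\frac{\E\norm{B(X,y_0)}^2}{mh}\le\frac M{mh}.
\end{equation}
It remains to bound the variance of $\norm Y^2$.  Write
$\tr B(x)B(x)^*=\ip{Ax}x$, so that $0\le A\le mM\cdot I$ and $\tr A=qmh$.  Given
$X$, the mean of $\norm Y^2$ is $\ip{AX}X/(mh)$.  This has variance
$\tr A^2/(qmh)^2\le M/(qh)$.  Given $X$, the variance of $\norm Y^2$ is
\begin{equation}
\frac{\tr\bigl(B(X)B(X)^*\bigr)^2}{(mh)^2}
\le\frac{M\norm X^2\ip{AX}X}{(mh)^2},
\end{equation}
and the right side has mean $(1+1/q)M/(mh)$.
\end{proof}

\section{Propagation of the defect}\label{section:prop}

For the rest of the article set
\begin{equation}
K=n^{1/25},\qquad\kappa=1/K,\qquad j=\lfloor n^{4/5}\rfloor .
\end{equation}
The following estimate holds for all holomorphic maps, proper or not.

\begin{prop}\label{prop:main}
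There are absolute constants $n_*$ and $c_0>0$ with the following property.
Let $n\ge n_*$ and $n\le N\le Kn$.  Suppose $G\colon\bB^n\to\bB^N$ is
holomorphic with $G(0)=0$, and $H\subset\C^n$ is a complex hyperplane through
$0$.  Then there is a $z\in H$ with $\rho(z)=\kappa$ and
\begin{equation}\label{eq:gamma}
\rho\bigl(G(z)\bigr)\,\lambda_j^G(z)\ge\gamma\,\lambda_j^G(0),
\qquad\text{where}\quad\gamma=\frac{c_0\,n}{N\log n}.
\end{equation}
\end{prop}

We use Kellogg's inequality~\cite{Kellogg}.  If $R$ is a homogeneous
polynomial of degree $d$ on a real Euclidean space and $\abs R\le1$ on the unit
sphere, then every derivative of $R$ in a unit direction is at most $d$ in
absolute value there.  Pairing with unit vectors and taking real parts gives
the same statement for complex valued and vector valued $R$.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
In this proof $C$ denotes absolute constants, and $n$ is larger than an
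absolute constant.  Let $\delta=\lambda_j^G(0)$.  We may assume $\delta>0$.
Put
\begin{equation}
q=j-1,\qquad m=\lfloor n/2\rfloor,\qquad r=\sqrt{1-\kappa},\qquad
L=\lceil24K\log K\rceil .
\end{equation}
Note that $q\ge K^{20}/2$ and $j/m\le CK^{-5}$.

\medskip
\emph{Step 1: two subspaces.}
Let $\mu_1\ge\cdots\ge\mu_{n-1}$ be the eigenvalues of the form $\ip{Dz}z$
restricted to $H$, with orthonormal eigenvectors $w_1,\ldots,w_{n-1}$.  By
interlacing, $\mu_q\ge\delta\ge\mu_{q+1}$.  For $i=1,\ldots,q$ we can therefore
choose a unit vector $e_i$ in the span of $w_i$ and $w_{q+i}$ with
$\ip{De_i}{e_i}=\delta$.  Let $V$ be the span of the $e_i$.  Let $W$ be the
span of $f_\nu=w_{2q+\nu}$, $\nu=1,\ldots,m$, and let $U=V\oplus W\subset H$.
Then
\begin{equation}\label{eq:VW}
\ip{Dz}z=\delta\norm z^2\quad\text{on $V$},\qquad
\ip{Dz}z\le\delta\norm z^2\quad\text{on $U$}.
\end{equation}
Define
\begin{equation}
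S=\{z\in U:\norm z=r\},\qquad
\varepsilon=\max_{z\in S}\ \rho\bigl(G(z)\bigr)\lambda_j^G(z).
\end{equation}
We must show that $\varepsilon\ge\gamma\delta$.

\medskip
\emph{Step 2: a polynomial that is small on $S$.}
On $U\cap\bB^n$ write
\begin{equation}
u(z)=\norm z^2-\norm{G(z)}^2=\sum_{k,l\ge1}u_{kl}(z),
\end{equation}
where $u_{11}=\ip{Dz}z$, and $u_{kl}=-\ip{G_k}{G_l}$ otherwise.  By
Lemma~\ref{lemma:coeff}, \eqref{eq:VW}, and Kellogg's inequality, for $z\in U$
and unit vectors $v\in U$,
\begin{equation}\label{eq:ukl}
\abs{u_{kl}(z)}\le2\delta\norm z^{k+l},\qquad
\abs{\partial_v\bar\partial_vu_{kl}(z)}\le2\delta(k+l)^2\norm z^{k+l-2}.
\end{equation}
For $z\in S$ consider the Hermitian form on $W$ given by
\begin{equation}
Q_z(v)=\rho\bigl(G(z)\bigr)\norm v^2-\kappa\norm{dG_zv}^2
=u(z)\norm v^2+\kappa\,\partial_v\bar\partial_vu(z).
\end{equation}
Summing \eqref{eq:ukl} with $r\le e^{-\kappa/2}$ gives
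$\abs{Q_z(v)}\le C\delta K^3\norm v^2$.

The $v\in W$ with $\ip vz=0$ and $\ip{dG_zv}{G(z)}=0$ form a subspace of
codimension at most $2$.  For such $v\ne0$, formula \eqref{eq:metric} gives
\begin{equation}
\frac{Q_z(v)}{\norm v^2}
=\rho\bigl(G(z)\bigr)\,\frac{\abs v_z^2-\abs{dG_zv}^2_{G(z)}}{\abs v_z^2}.
\end{equation}
By the min-max principle, all but at most $j-1$ eigenvalues of the restriction
of $Q_z$ to this subspace lie in $[0,\varepsilon]$.  Therefore
\begin{equation}\label{eq:trace}
\frac{\abs{\tr Q_z}}m\le\varepsilon+C\,\frac{j+1}m\,\delta K^3
\le\varepsilon+C\delta K^{-2}.
\end{equation}

Now truncate.  Let $P=G_1+\cdots+G_L$, restricted to $U$, write $\partial_\nu$
for the derivative in the direction $f_\nu$, and define on $U$ the real
polynomial
\begin{equation}\label{eq:g}
g(z)=\norm z^2+\kappa-\norm{P(z)}^2
-\frac\kappa m\sum_{\nu=1}^m\norm{\partial_\nu P(z)}^2
=\sum_{k,l\le L}\Bigl(u_{kl}
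+\frac\kappa m\sum_{\nu=1}^m\partial_\nu\bar\partial_\nu u_{kl}\Bigr).
\end{equation}
On $S$, the same sum taken over all $k,l$ equals $\tr Q_z/m$.  By
\eqref{eq:ukl}, the omitted terms contribute at most
\begin{equation}
C\delta\sum_{d>L}d^3e^{-\kappa d/2}\le C\delta K^4e^{-\kappa L/4}
\le C\delta K^{-2}.
\end{equation}
Combining with \eqref{eq:trace}, we obtain
\begin{equation}\label{eq:gsmall}
\abs g\le\varepsilon+C\delta K^{-2}\qquad\text{on $S$.}
\end{equation}
Also by \eqref{eq:ukl}, $g$ has degree at most $2L$, and each of its
homogeneous parts is bounded by $C\delta L^3$ on the unit sphere of $U$.

\medskip
\emph{Step 3: the mixed second derivatives are small.}
For $z\in U$ let
\begin{equation}
h(z)=\frac1{qm}\sum_{i,\nu}\norm{\partial_{e_i}\partial_{f_\nu}P(z)}^2 .
\end{equation}
We claim that for all $z_0\in U$ with $\norm{z_0}<r$,
\begin{equation}\label{eq:hess}
\sigma^2h(z_0)\le\Theta\overset{\text{def}}{=}
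C\Bigl(\frac Nn\,\varepsilon+\delta K^{-1/2}\Bigr),
\qquad\text{where}\quad\sigma=\frac{r^2-\norm{z_0}^2}2 .
\end{equation}
There is nothing to prove unless $h(z_0)\ge\delta K^{-1/2}$, so assume this.
We apply section~\ref{section:gauss} to $B(x,y)=\partial_x\partial_yP(z_0)$.
By Lemma~\ref{lemma:coeff} and Kellogg's inequality,
\begin{equation}
\norm{B(x,y)}\le\sum_{k=2}^Lk^2\sqrt\delta\,\norm x\,\norm y ,
\end{equation}
so we may take $M=L^6\delta$.  Put
\begin{equation}
Z=z_0+\sqrt\sigma(X+Y),\qquad Z'=z_0+\sqrt\sigma(X'+Y).
\end{equation}
Then $\E\norm Z^2=\E\norm{Z'}^2=r^2$.  Apply Lemma~\ref{lemma:wick} to
\begin{equation}
\Phi(x,y)=\Bigl(P,\sqrt{\kappa/m}\,\partial_1P,\ldots,
\sqrt{\kappa/m}\,\partial_mP\Bigr)\bigl(z_0+\sqrt\sigma(x+y)\bigr).
\end{equation}
By \eqref{eq:g} the conclusion reads
\begin{equation}\label{eq:gain}
\frac mN\,\sigma^2h(z_0)\le\E g(Z')-\E g(Z).
\end{equation}

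We compare $Z$ with its radial projection $\hat Z\in S$ (chosen arbitrarily if
$Z=0$).  Let $\eta=\norm Z^2-r^2$ and $\omega=\norm\eta_{L^2}$.  By
Lemma~\ref{lemma:conc},
\begin{equation}
\omega\le C\Bigl(\frac{L^6\delta}{q\,h(z_0)}\Bigr)^{1/2}\le CL^3K^{-39/4}.
\end{equation}
In particular $L^3\omega\le1$.  For $0\le d\le2L$ we have
$\bigl\lvert\norm Z^d-r^d\bigr\rvert\le CL\abs\eta(1+\abs\eta)^L$.  Summing over
the homogeneous parts of $g$ gives
\begin{equation}
\abs{g(Z)-g(\hat Z)}\le C\delta L^5\abs\eta(1+\abs\eta)^L .
\end{equation}
The variable $\eta$ is a polynomial of degree at most $4$ in Gaussians.  By the
Cauchy--Schwarz inequality and \eqref{eq:hyper} with $s=2L$,
\begin{equation}
\E\abs{g(Z)-g(\hat Z)}\le C\delta L^5\omega\,(1+4L^2\omega)^L
\le C\delta L^8K^{-39/4}\le C\delta K^{-3/2}.
\end{equation}
The same holds for $Z'$.  By \eqref{eq:gsmall}, the right side of
\eqref{eq:gain} is thus at most $2\varepsilon+C\delta K^{-3/2}$.  As $N\le Kn$,
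the claim \eqref{eq:hess} follows.

\medskip
\emph{Step 4: integration.}
Write $P(x+y)=\sum P_{kl}(x,y)$ for $x\in V$, $y\in W$, where $P_{kl}$ has
bidegree $(k,l)$.  All averages in this step are over the product of the unit
spheres of $V$ and $W$.  Let $c_{kl}$ be the average of $\norm{P_{kl}}^2$.  By
Lemma~\ref{lemma:coeff} and \eqref{eq:VW},
\begin{equation}\label{eq:ckl}
c_{10}=1-\delta,\qquad\sum_{k\ge2}c_{k0}\le\delta,\qquad
\sum_{l\ge1}c_{0l}\le1 .
\end{equation}
If $R$ is a holomorphic homogeneous polynomial of degree $k$ on $\C^q$, then
the average of $\sum_i\abs{\partial_{e_i}R}^2$ over the unit sphere is
$k(q+k-1)$ times the average of $\abs R^2$.  This is checked on monomials.  Put
\begin{equation}
k^*=\frac{k(q+k-1)}q\ge k,\qquad l^*=\frac{l(m+l-1)}m\in[l,l^2].
\end{equation}
Terms of different bidegrees are orthogonal, so the average of
$h(\sqrt s\,x+\sqrt t\,y)$ is
\begin{equation}
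\psi(s,t)=\sum_{k,l\ge1}k^*l^*c_{kl}\,s^{k-1}t^{l-1}.
\end{equation}
This polynomial has nonnegative coefficients and degree less than $L$.  Hence
$\psi(s,t)\le4\psi\bigl((1-\frac1L)s,(1-\frac1L)t\bigr)$, and \eqref{eq:hess}
gives
\begin{equation}\label{eq:psi}
\psi(s,t)\le\frac{C\Theta}{(r^2-s-t+1/L)^2}
\qquad\text{for $s,t\ge0$, $s+t\le r^2$.}
\end{equation}

Now fix $s=t=r^2/2$.  The points $\sqrt s\,x+\sqrt t\,y$ lie in $S$, and by
\eqref{eq:g} the average of $g$ over them is $I_1+I_2-I_3$, where
\begin{align}
I_1&=s-\sum_{k\ge1}c_{k0}s^k,\\
I_2&=t+\kappa-\sum_{l\ge1}c_{0l}\bigl(t^l+\kappa l^*t^{l-1}\bigr),\\
I_3&=\sum_{k,l\ge1}c_{kl}s^k\bigl(t^l+\kappa l^*t^{l-1}\bigr).
\end{align}
We may assume $\kappa\le1/9$, so $4/9\le s\le1/2$.  By \eqref{eq:ckl},
$I_1\ge\delta s(1-s)\ge\delta/5$.  Next,
$t^l+\kappa l^*t^{l-1}\le t+\kappa$ for all $l\ge1$.  This is an equality for
$l=1$, and for $l\ge2$ it follows from $t\le1/2$ and $l^22^{2-l}\le9/2$.  So
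$I_2\ge0$ by \eqref{eq:ckl}.  Finally, comparing coefficients and using
\eqref{eq:psi},
\begin{equation}
I_3\le\int_0^s\!\int_0^t\psi(s',t')\,dt'\,ds'+\kappa\int_0^s\psi(s',t)\,ds'
\le C\Theta(\log L+\kappa L)\le C\Theta\log n .
\end{equation}
By \eqref{eq:gsmall}, $I_1+I_2-I_3\le\varepsilon+C\delta K^{-2}$.  Therefore
\begin{equation}
\frac\delta5\le C\,\frac Nn\,\varepsilon\log n+C\delta K^{-1/2}\log n .
\end{equation}
For large $n$ the last term is at most $\delta/10$, and \eqref{eq:gamma}
follows.
\end{proof}

\section{Maps of balls}\label{section:balls}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Choose $0<c<\min(c_0/4,1/2)$ so small that \eqref{eq:range} forces $n\ge n_*$
and $\kappa\le1/4$.  Then \eqref{eq:range} also gives $N\le Kn$ and
\begin{equation}\label{eq:beats}
\gamma/4>\kappa^\alpha .
\end{equation}
Define $\Lambda(a)=\rho\bigl(F(a)\bigr)\lambda_j^F(a)$.

Given $a\in\bB^n$, apply Proposition~\ref{prop:main} to
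$G=\varphi_{F(a)}\circ F\circ\varphi_a$ and to a hyperplane $H$ orthogonal to
$a$.  Let $z$ be the resulting point and put $a'=\varphi_a(z)$.  By
\eqref{eq:aut},
\begin{equation}
\rho(a')=\kappa\rho(a),\qquad\norm{a'-a}\le\sqrt{\rho(a)},\qquad
\rho\bigl(F(a')\bigr)\ge\tfrac14\,\rho\bigl(F(a)\bigr)\rho\bigl(G(z)\bigr).
\end{equation}
As $\lambda_j^G(0)=\lambda_j^F(a)$ and $\lambda_j^G(z)=\lambda_j^F(a')$, we get
$\Lambda(a')\ge(\gamma/4)\Lambda(a)$.

Iterating produces points $a=a_0,a_1,a_2,\ldots$ with
$\rho(a_i)=\kappa^i\rho(a)$, all within distance $2\sqrt{\rho(a)}$ of $a$.  If
$a$ is close enough to the given boundary point, then the hypothesis on $F$
applies at every $a_i$.  Hence, with $C'$ independent of $i$,
\begin{equation}
(\gamma/4)^i\Lambda(a)\le\Lambda(a_i)\le\rho\bigl(F(a_i)\bigr)
\le C'\kappa^{i\alpha}.
\end{equation}
By \eqref{eq:beats}, $\Lambda(a)=0$.  So $\lambda_j^F$, and with it
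$\lambda_n^F$, vanishes on an open set.  Lemma~\ref{lemma:rational} finishes
the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
Near the given point the boundary values of $F$ have norm $1$.  Thus
\begin{equation}
1-\norm{F(z)}\le\bigl\lVert F(z/\norm z)-F(z)\bigr\rVert\le C(1-\norm z)^\alpha .
\end{equation}
For $n$ large depending on $\alpha$ we have
$2n-2\le n^{1+\alpha/26}\le c\,n^{1+\alpha/25}/\log n$.  Part (i) follows from
Theorem~\ref{thm:growth}.  The map then has no poles on the closed ball, and
part (ii) follows from (B).
\end{proof}

Theorem~\ref{thm:growth} can also be read as a statement about all holomorphic
maps of balls.

\begin{cor}
Let $2\le n\le N$, and suppose the holomorphic map $F\colon\bB^n\to\bB^N$ is
not a rational proper map.  Then at every point $p$ of the sphere,
\begin{equation}
\liminf_{z\to p}\frac{\log(1-\norm{F(z)})}{\log(1-\norm z)}
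\le\frac{25}{\log n}\,\log\frac{N\log n}{c\,n}.
\end{equation}
\end{cor}

\begin{proof}
Call the right side $\alpha$; it is positive.  The left side is at most $1$ by
the Schwarz lemma, so we may assume $\alpha<1$.  Then \eqref{eq:range} holds.
If the inequality failed, Theorem~\ref{thm:growth} would apply.
\end{proof}

\section{Maps of strictly pseudoconvex domains}\label{section:domains}

Let $F\colon\Omega\to\Omega'$ be as in Theorem~\ref{thm:domains}, and let
$\varrho$ and $\varrho'$ be the functions defining the two metrics.  Let
$\lambda_1^F(a)\ge\cdots\ge\lambda_n^F(a)$ be the eigenvalues of
$\abs v_\Omega^2-\abs{dF_av}_{\Omega'}^2$ with respect to $\abs v_\Omega^2$.
They are at most $1$, but may now be negative.  In this section constants may
depend on $F$, the domains, and the dimensions.  Since $F$ is proper and
$C^\alpha$,
\begin{equation}\label{eq:holderdom}
\varrho'\circ F\le C\varrho^\alpha .
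\end{equation}
Put $\theta=\alpha/20$.  We first rescale $F$ to maps of balls.

\begin{lemma}\label{lemma:scale}
For each $a\in\Omega$ near $\partial\Omega$ there are a holomorphic embedding
$\Psi_a\colon\bB^n\to\Omega$ with $\Psi_a(0)=a$, and a holomorphic map
$G_a=(G_{a,1},\ldots,G_{a,N})\colon\bB^n\to\bB^N$ with $G_a(0)=0$, such that
\begin{equation}\label{eq:scale}
\frac{\varrho\circ\Psi_a}{\varrho(a)}
=\frac{\rho(z)}{\abs{1-z_1}^2}+O\bigl(\varrho(a)^{2\theta}\bigr),
\qquad
\frac{\varrho'\circ F\circ\Psi_a}{\varrho'(F(a))}
=\frac{\rho(G_a)}{\abs{1-G_{a,1}}^2}+O\bigl(\varrho(a)^{2\theta}\bigr)
\end{equation}
in the $C^2$ norm on each compact subset of $\bB^n$.  Consequently, on each
compact subset,
\begin{equation}\label{eq:eigscale}
\lambda_i^F\circ\Psi_a=\lambda_i^{G_a}+O\bigl(\varrho(a)^{2\theta}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Taylor's formula gives
\begin{equation}\label{eq:taylor}
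\varrho(a+\zeta)=\varrho(a)-2\Re\ell_a(\zeta)-\mathcal L_a(\zeta)
+O(\norm\zeta^3).
\end{equation}
Here $\ell_a$ is a holomorphic quadratic polynomial with $\ell_a(0)=0$ and
nonzero linear part, and $\mathcal L_a$ is a positive definite Hermitian form.
Let $\pi_a$ be the $\mathcal L_a$-orthogonal projection onto the kernel of the
linear part of $\ell_a$.  Identify this kernel, with the form $\mathcal L_a$,
isometrically with $\C^{n-1}$.  Then $(\ell_a,\pi_a)$ is a coordinate system on
a neighborhood of $0$ of uniform size.  Moreover
$\mathcal L_a(\zeta)\ge\norm{\pi_a\zeta}^2$, and the difference is a bounded
multiple of $\abs{\ell_a(\zeta)}^2$ up to terms of third order.  Define
\begin{equation}
T_a(a+\zeta)=\Bigl(\frac{\ell_a(\zeta)}{\varrho(a)},
\frac{\pi_a\zeta}{\sqrt{\varrho(a)}}\Bigr)=(w_1,w')=w .
\end{equation}
If $R\ge1$ and $R\sqrt{\varrho(a)}$ is small, then for $\norm w\le R$,
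\begin{equation}\label{eq:siegel}
\frac{\varrho\circ T_a^{-1}(w)}{\varrho(a)}
=1-2\Re w_1-\norm{w'}^2+O\bigl(R^3\sqrt{\varrho(a)}\bigr).
\end{equation}
For fixed $R$ this holds in the $C^2$ norm.

The Cayley map $\sC(z)=(-z_1,z')/(1-z_1)$ takes the ball biholomorphically onto
the domain $1-2\Re w_1-\norm{w'}^2>0$, and it pulls this defining function back
to $\rho(z)/\abs{1-z_1}^2$.  Put $t=\varrho(a)^{1/10}$ and
\begin{equation}
\Psi_a(z)=T_a^{-1}\bigl(\sC((1-t)z)\bigr).
\end{equation}
We may use \eqref{eq:siegel} with $R=1/t$.  The main term is at least $t/4$ and
the error is $O(t^2)$.  So $\Psi_a$ maps $\bB^n$ into $\Omega$, and the first
estimate in \eqref{eq:scale} holds.

The image of $\Psi_a$ has diameter $O(\varrho(a)^{2/5})$.  Hence $F\circ\Psi_a$
takes values within distance $\eta=C\varrho(a)^{2\alpha/5}$ of $b=F(a)$.  Make
the same constructions for $\Omega'$ at $b$.  By \eqref{eq:taylor}, for
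$\norm\zeta\le\eta$,
\begin{equation}
\varrho'(b+\zeta)\le\varrho'(b)-2\Re\ell_b(\zeta)
-(1-C'\eta)\norm{\pi_b\zeta}^2 .
\end{equation}
Let $\tilde T_b$ be $T_b$ with its last $N-1$ components multiplied by
$\sqrt{1-C'\eta}$.  The inequality shows that $\tilde T_b\circ F\circ\Psi_a$
takes values in $\sC(\bB^N)$.  Define
$G_a=\sC^{-1}\circ\tilde T_b\circ F\circ\Psi_a$.  Then $G_a(0)=0$, so on a
compact set $G_a$ has bounded derivatives and stays in a fixed compact subset
of $\bB^N$.  By \eqref{eq:siegel} for $\Omega'$, the error in the second
estimate of \eqref{eq:scale} is $O\bigl(\eta+\sqrt{\varrho'(b)}\bigr)$.  This is
$O(\varrho(a)^{2\theta})$ by \eqref{eq:holderdom}.

Applying $\partial\bar\partial\log$ to \eqref{eq:scale} removes the
denominators on the right and gives \eqref{eq:eigscale}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:domains}]
As $N\le2n$, the number $\gamma$ in \eqref{eq:gamma} is at least
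$c_0/(2\log n)$.  Choose $n_1(\alpha)\ge n_*$ so that for $n\ge n_1(\alpha)$ we
have $K>2$ and
\begin{equation}\label{eq:beats2}
\gamma/20>(2\kappa)^\theta .
\end{equation}

\medskip
\emph{Step 1: $\lambda_j^F<\varrho^\theta$ near $\partial\Omega$.}
Suppose $\varrho(a)$ is small and $\lambda_j^F(a)\ge\varrho(a)^\theta$.  By
\eqref{eq:eigscale}, $\lambda_j^{G_a}(0)\ge\lambda_j^F(a)/2$.
Proposition~\ref{prop:main} gives a point $z$ with $z_1=0$, $\rho(z)=\kappa$, and
\begin{equation}
\lambda_j^{G_a}(z)\ge\rho\bigl(G_a(z)\bigr)\lambda_j^{G_a}(z)
\ge\frac\gamma2\,\lambda_j^F(a).
\end{equation}
Put $a'=\Psi_a(z)$.  The right side is at least $\gamma\varrho(a)^\theta/2$, and
$\rho(G_a(z))\ge\kappa$.  So the errors in Lemma~\ref{lemma:scale} can be
absorbed, and
\begin{equation}
\varrho(a')\le2\kappa\varrho(a),\qquad
\lambda_j^F(a')\ge\tfrac12\lambda_j^{G_a}(z),\qquad
\varrho'\bigl(F(a')\bigr)\ge\tfrac15\,\varrho'\bigl(F(a)\bigr)
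\rho\bigl(G_a(z)\bigr).
\end{equation}
By \eqref{eq:beats2},
$\lambda_j^F(a')\ge(\gamma/4)\varrho(a)^\theta\ge\varrho(a')^\theta$, so the step
can be repeated from $a'$.  At each step $(\varrho'\circ F)\,\lambda_j^F$ is
multiplied by at least $\gamma/20$.  But after $i$ steps this quantity is at most
$C(2\kappa)^{i\alpha}$ by \eqref{eq:holderdom}.  This contradicts
\eqref{eq:beats2}.

\medskip
\emph{Step 2: the limits are linear.}
The maps $G_a$ form a normal family.  Let $G\colon\bB^n\to\bB^N$ be a limit of
$G_a$ along a sequence $a\to\partial\Omega$.  By Step 1 and \eqref{eq:eigscale},
$\lambda_j^G\equiv0$.  By Lemma~\ref{lemma:rational} and (B), $G$ is linear.  As
$G(0)=0$, it is a linear isometry $\C^n\to\C^N$.  Every limit therefore has zero
defect.  By \eqref{eq:eigscale}, all $\lambda_i^F(a)$ tend to $0$ as
$a\to\partial\Omega$.  This is the first assertion of the theorem.

\medskip
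\emph{Step 3: the H\"older exponent.}
For $p\in\partial\Omega$ with inner unit normal $\nu_p$, put
\begin{equation}
a(\tau)=p+e^\tau\nu_p,\qquad y(\tau)=\frac1{\varrho'(F(a(\tau)))},\qquad
\phi=(\log y)' .
\end{equation}
Let $\tau\to-\infty$, allowing $p$ to vary, and pass to a subsequence along
which $G_{a(\tau)}$ tends to a linear isometry $G$.  By the definition of $T_a$,
the curve $x\mapsto T_{a(\tau)}(a(\tau+x))$ tends to
$\bigl((1-e^x)/2,0\bigr)=\sC(s,0)$, where $s=\tanh(x/2)$.  So by
\eqref{eq:scale},
\begin{equation}
\frac{y(\tau+x)}{y(\tau)}\to\frac{\abs{1-\beta s}^2}{1-s^2}
\end{equation}
in $C^2$ near $x=0$, where $\beta$ is the first component of $G(1,0,\ldots,0)$.
At $x=0$ the logarithm of the limit has first derivative $-\Re\beta$ and second
derivative $(1+\abs\beta^2)/2-(\Re\beta)^2$.  It follows that
\begin{equation}
\phi'\ge\frac{1-\phi^2}2-o(1)
\qquad\text{as $\tau\to-\infty$, uniformly in $p$.}
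\end{equation}

Fix $0<\varepsilon<1$.  Choose $\tau_0$, independent of $p$, such that
$\phi'(\tau)\ge\varepsilon/4$ whenever $\tau\le\tau_0$ and
$\abs{\phi(\tau)}\le1-\varepsilon$.  Suppose $\phi(\tau_1)>-1+\varepsilon$ for
some $\tau_1<\tau_0$.  Then $\phi>-1$ on $[\tau_1,\tau_0]$, and $\phi\ge0$ on the
part of this interval beyond $\tau_1+4/\varepsilon$.  Hence
$y(\tau_0)\ge e^{-4/\varepsilon}y(\tau_1)$.  Now $y(\tau_0)$ is bounded uniformly
in $p$, while $y(\tau_1)\to\infty$ uniformly as $\tau_1\to-\infty$ by
\eqref{eq:holderdom}.  So $\phi\le-1+\varepsilon$ for all sufficiently negative
$\tau$, uniformly in $p$.  Integrating gives
$\varrho'\circ F\le C\varrho^{1-\varepsilon}$.

By the definition of the metrics and Step 2, near the boundary
\begin{equation}
\norm{dF\,v}^2\le C(\varrho'\circ F)\abs{dF\,v}_{\Omega'}^2
\le C(\varrho'\circ F)\abs v_\Omega^2
\le C\varrho^{-1-\varepsilon}\norm v^2 .
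\end{equation}
By the Hardy--Littlewood lemma, $F\in C^{(1-\varepsilon)/2}(\overline\Omega)$.
\end{proof}

\begin{remark}
For $N\le2n-2$ and large $n$, the infimum of the H\"older exponents that force
linearity is at most $26\log\log n/\log n$.  We do not know its true order.  Nor
does the argument above show that the maps in Theorem~\ref{thm:domains} are
smooth up to the boundary.
\end{remark}

\end{document}
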